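\documentclass{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Af}{\mathbf{A}_{\mathrm{f}}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
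\newcommand{\G}{\Gamma}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}

\begin{document}

\title[Eisenstein quotients over $S_n$-fields]{Theta series modulo $p$ and the
Mordell--Weil groups of Eisenstein quotients over $S_n$-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a prime, $p$ an odd prime dividing the numerator of $(N-1)/12$, and
$J^{(p)}$ the $p$-Eisenstein quotient of $J_0(N)$. Mazur showed that
$J^{(p)}(\Q)$ is finite. We prove that for every $n\geq 2$ there are infinitely
many totally real fields $K$ of degree $n$, with Galois closure of group $S_n$,
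such that $J^{(p)}(K)=J^{(p)}(\Q)$ and $X_0(N)(K)=X_0(N)(\Q)$. In particular the
elliptic curve $X_0(11)$ has rank zero over infinitely many $S_n$-fields of each
degree. Ribet's lattice reduces the vanishing of the Selmer group to a condition
on the class number and the units of $K$. We find fields satisfying it by means of
a theta series in characteristic $p$, built from the coherent cohomology of an
indefinite line bundle on a power of the Tate curve.
\end{abstract}

\maketitle

\section{Introduction}

Following Mazur and Rubin \cite{MR}, one calls a variety $X/\Q$
\emph{diophantine-stable} in a number field $K$ if $X(K)=X(\Q)$. A typical field
of degree $n$ is an \emph{$S_n$-field}, meaning that its Galois closure has group
$S_n$. One expects every abelian variety, and every curve of positive genus, to be
stable in infinitely many $S_n$-fields for each $n$. This is an open problem. In
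this paper we settle it for Mazur's Eisenstein quotients at odd primes and for the
corresponding modular curves.

Let $N$ be a prime and $p$ an odd prime dividing the numerator of $(N-1)/12$. The
$p$-Eisenstein quotient $J^{(p)}$ of $J_0(N)$ is then a non-zero abelian variety,
and $J^{(p)}(\Q)$ is finite \cite{Mazur}. We prove that for every $n\geq 2$ there
are infinitely many totally real $S_n$-fields $K$ with
\begin{equation}\label{intro}
J^{(p)}(K)=J^{(p)}(\Q)\qquad\text{and}\qquad X_0(N)(K)=X_0(N)(\Q).
\end{equation}
Any finite set of primes may be required to split completely in $K$. The varieties
$J^{(p)}$ have no factor with complex multiplication, and they include elliptic
curves of conductor $11$, $19$ and $37$.

Most known stability theorems concern abelian or solvable extensions. For $n=2$,
finiteness of $J^{(p)}(K)$ for infinitely many $K$ follows from Waldspurger
\cite{Wald} and Kolyvagin--Logachev \cite{KL}. Rohrlich \cite{Rohrlich} and Kato
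\cite{Kato} control the rank in cyclotomic towers. Mazur and Rubin \cite{MR} treat
cyclic extensions of suitable prime power degrees, Shnidman and Weiss \cite{SW}
pure extensions, and Keliher \cite{Keliher} quartic ones. For general $n$, Lemke
Oliver and Thorne \cite{LT} construct many $S_n$-fields over which the rank of an
elliptic curve \emph{grows}. When $2n$ is less than the gonality of $X_0(N)$, the
second equality in (\ref{intro}) holds for almost all $K$ by \cite{Frey}. We know
of no earlier result which gives either equality for a fixed $N$ and all $n$.

The proof has two parts. The first is a descent. A newform occurring in $J^{(p)}$
is congruent to an Eisenstein series, so by Ribet's lemma \cite{Ribet} its Galois
representation has a lattice whose reduction is a non-split extension of $\mu_p$
by $\Z/p$. For this lattice the Selmer group over $K$ is as small as possible once
three conditions hold: $N$ splits completely in $K$, the class number of $K$ is
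prime to $p$, and the units of $K$ stay independent modulo $p$-th powers after
reduction modulo $N$. We call such fields \emph{$(N,p)$-regular}.

The second and longer part constructs $(N,p)$-regular fields. The units of a
totally real field of degree $n$ define compact tori in the locally symmetric
space of $\SL_n$. A cup product of $n-1$ analogues of the class of the Shimura
covering of $X_0(N)$ has a total period over these tori which detects regularity.
We put the periods into a theta series with coefficients in $\ov{\F}_p$ and show
that this series vanishes at one cusp only if it vanishes at another. At the second
cusp reducible characteristic polynomials appear. One coefficient there is computed
from a regular field of degree $n-1$, and it is not zero. This gives an induction
on $n$ which starts from $\Q$.

With complex coefficients the modularity of such series is due to Kudla and Millson
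\cite{KuM}; the passage from their cycles to flats for $\GL_n$ also occurs in
\cite{MSY}. That theory does not suffice here, because we do not know that our
class lifts to characteristic zero. We construct the series algebraically instead.
The link between indefinite theta series and indefinite line bundles goes back to
Polishchuk \cite{Pol}, and equivariant cohomology of abelian varieties is used to
construct cocycles for arithmetic groups in \cite{KS} and \cite{BCG}. In degree
two, forms of half-integral weight modulo $p$ are an established tool for
indivisibility theorems \cite{Bruinier}, \cite{Ono}. The closest earlier work is
that of Lecouturier and Maire \cite{LM}, who study the ray class groups modulo $N$
of real quadratic fields in this way. The relevance of these groups to real
quadratic twists of $J_0(N)$ was found by Lecouturier and Wang.

Our result has limits. The prime $p$ must be odd, so the levels
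$N=17,97,193,\dots$ of the form $2^a+1$ or $3\cdot 2^a+1$ are not covered. The
method produces only totally real fields and does not count them. It also does not
prove that $L(J^{(p)}/K,1)\neq 0$.

The main results are Theorem \ref{thmfields}, on the existence of regular fields,
and Theorem \ref{thmmain}, which contains (\ref{intro}). Section \ref{notation}
fixes notation. In section \ref{theta} we construct the theta series and compare
its two expansions. In section \ref{periods} we define the Shimura class and
compute its periods, and in section \ref{fields} we carry out the induction. The
descent occupies section \ref{selmer}.

\section{Notation and Terminology}\label{notation}

\subsection{Number fields}

We fix an odd prime $p$, a prime $N\equiv 1\pmod p$ and a surjective homomorphism
$\log:\F_N^\times\to\F_p$. Note that $\log(-1)=0$. We put $k=\ov{\F}_p$. The ring
of integers and the class number of a number field $K$ are $\Oo_K$ and $h_K$, and
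$\Af$ is the ring of finite adeles of $\Q$.

Let $K$ be totally real of degree $n$ and suppose that $N$ splits completely in
$K$. Then $\Oo_K/N\cong\F_N^n$, and applying $\log$ to each coordinate gives a map
$\log_K:\Oo_K^\times\to\F_p^n$. Units have norm $\pm1$, so the image lies in the
hyperplane of vectors with coordinate sum zero.

\begin{definition}
Such a field $K$ is \emph{$(N,p)$-regular} if $p\nmid h_K$ and the image of
$\log_K$ has dimension $n-1$.
\end{definition}

\begin{lemma}\label{cft}
Let $K$ be $(N,p)$-regular.
\begin{itemize}
\item[(i)] A class in $K^\times\otimes\F_p$ which has valuation zero at all finite
places and is locally trivial at the places above $N$ is trivial.
\item[(ii)] The characters $\mathrm{Gal}(\ov K/K)\to\F_p$ unramified outside $N$
form a space of dimension one.
\end{itemize}
\end{lemma}

\begin{proof}
Since $p\nmid h_K$, a class as in (i) lies in $\Oo_K^\times\otimes\F_p$. This
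space has dimension $n-1$, so $\log_K$ is injective on it. The characters in (ii)
are those of the ray class group modulo $N$. As $p\nmid h_K$, the tensor product of
that group with $\F_p$ is the cokernel of $\log_K$.
\end{proof}

As in \cite{Mazur}, a prime $\ell\nmid pN$ is called \emph{good} if
$\ell\not\equiv1\pmod p$ and $\log\ell\neq0$. There are infinitely many good primes
by Dirichlet's theorem.

\subsection{The symmetric space}

Let $n\geq2$ and $\nu=n(n-1)/2$. Put $L=M_n(\Z)$, $V=M_n(\R)$,
$$\la X,Y\ra=\tr(XY),\qquad Q(X)=\tfrac12\la X,X\ra.$$
The lattice $L$ is self-dual. The group $\SL_n$ acts on $V$ by conjugation, which we
write as $\gamma\cdot X$.

Let $\mD$ be the space of inner products on $\R^n$ up to scalars. It has dimension
$\nu+n-1$, and we fix an orientation of it. For $H\in\mD$ let $V_H\subset V$ be the
space of $H$-self-adjoint matrices, which has codimension $\nu$, and let $|X|_H$ be
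the Hilbert--Schmidt norm. Then
\begin{equation}\label{HS}
|\la X,Y\ra|\leq|X|_H|Y|_H,\qquad\text{and}\qquad 2Q(X)=|X|_H^2\ \text{ if }X\in V_H.
\end{equation}

Let $\ov\mD$ be the Borel--Serre enlargement of $\mD$ \cite{BS}. It is a
contractible manifold with corners. A torsion-free subgroup of finite index in
$\SL_n(\Z)$ acts on it freely and properly, with compact quotient. The boundary is
the locally finite union of closed contractible sets $F_W$, one for each subspace
$0\neq W\subsetneq\Q^n$. We call them \emph{walls}. Two walls meet only if one of
the two subspaces contains the other. Put
$$\fn_W=\{Y\in V\mid Y\R^n\subset W\otimes\R,\ YW=0\}.$$
The wall $F_W$ is approached as $W$ becomes short relative to $\Q^n/W$. In
horospherical coordinates one reads off that
\begin{equation}\label{contract}
|Y|_H\to0\quad\text{if $Y\in\fn_W$ and $H\in\mD$ tends to a point of $F_W$.}
\end{equation}
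A collar of the boundary of the quotient gives an equivariant homotopy
$\rho_\tau:\ov\mD\to\ov\mD$, $0\leq\tau\leq1$, with $\rho_0=\mathrm{id}$ and
$\rho_\tau(\ov\mD)\subset\mD$ for $\tau>0$. The \emph{reduction} of $W$ modulo a
prime $r$ is the image of $W\cap\Z^n$ in $\F_r^n$.

\section{Theta series modulo $p$}\label{theta}

In this section we attach two power series to a mod $p$ cohomology class and prove
that they vanish together (Theorem \ref{cusps}). We fix the following data:
\begin{itemize}
\item a prime $w$, a positive multiple $M$ of $w$, and a matrix $X_0\in L$ whose
characteristic polynomial is separable modulo $w$;
\item a prime $\ell\nmid2pM$, a matrix $\Pi\in L$, and an injective character
$\psi:\Z/\ell^2\to k^\times$;
\item a torsion-free subgroup $\G\subset\SL_n(\Z)$ of finite index which fixes $X_0$
modulo $M$ and $\Pi$ modulo $\ell^2$.
\end{itemize}
We allow $p$ to divide $M$. Put
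$$\alpha_1=\frac{X_0}{M}+\frac{\Pi}{\ell^2},\quad \chi_1(X)=1,\qquad
\alpha_2=\frac{X_0}{M},\quad\chi_2(X)=\psi(\la\Pi,X-\alpha_2\ra).$$
The coset $\alpha_i+L$ is stable under $\G$, and $\chi_i$ is a $\G$-invariant
function on it. We drop the index $i$ from statements which hold for both values.

\subsection{Special cycles}

Call $W$ \emph{exceptional} if its reduction modulo $w$ is stable under $X_0$. Let
$\mD^*$ be the open subset of $\ov\mD$ obtained by removing the exceptional walls,
and put $\mY^*=\G\backslash\mD^*$. This is an oriented manifold with boundary. Over
any field, the orthogonal complement of $\fn_W$ consists of the matrices preserving
$W$. So for non-exceptional $W$ there is $Y\in\fn_W\cap L$ with
$w\nmid\la X_0,Y\ra$, and therefore
\begin{equation}\label{nonint}
\la\alpha,Y\ra\notin\Z\quad\text{for some }Y\in\fn_W\cap L.
\end{equation}
Let $\mZ=\{(H,X)\in\mD\times V\mid X\in V_H\}$, and let $\ov\mZ$ be its closure in
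$\mD^*\times V$.

\begin{lemma}\label{finite}
Let $C\subset\mD^*$ be compact. Let $I\subset V$ be a subspace such that, for each
$Y\in I$, the function $H\mapsto|Y|_H$ on $\mD$ is bounded near $C$. Let
$C'\subset I$ be compact, and let $\mX$ be the set of $X\in\alpha+L$ for which
$C\times(X+C')$ meets $\ov\mZ$.
\begin{itemize}
\item[(i)] For $y\in I$ and $b\in\R$, only finitely many $X\in\mX$ satisfy
$Q(X)+\la X,y\ra\leq b$.
\item[(ii)] If $C$ lies in the boundary of $\mD^*$, then $\mX$ is empty.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose otherwise. Take a sequence $X_j\in\mX$ on which $Q(X_j)+\la X_j,y\ra$ is
bounded above, with distinct terms in case (i) and constant in case (ii). Choose
$H_j^0\in C$ and $Y_j\in C'$ with $(H_j^0,X_j+Y_j)\in\ov\mZ$. We may assume that
$H_j^0\to H\in C$. By the definition of $\ov\mZ$ there are $H_j\in\mD$ and
$X_j'\in V_{H_j}$ with
$$H_j\to H,\qquad X_j'-X_j-Y_j\to0,\qquad Q(X_j')-Q(X_j+Y_j)\to0.$$
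By (\ref{HS}) and the hypothesis on $I$,
\begin{align*}
Q(X_j)+\la X_j,y\ra&=Q(X_j')+\la X_j',y-Y_j\ra+O(1)\\
&=\tfrac12|X_j'|_{H_j}^2+O(|X_j'|_{H_j})+O(1).
\end{align*}
Hence $|X_j'|_{H_j}$ is bounded. If $H\in\mD$, we are in case (i) and the $X_j$ are
bounded, which is absurd. So $H\in F_W$ with $W$ non-exceptional. Take $Y$ as in
(\ref{nonint}). By (\ref{HS}) and (\ref{contract}), both $\la X_j',Y\ra$ and
$\la Y_j,Y\ra$ tend to $0$. Thus $\la X_j,Y\ra\to0$. This is impossible, since
$\la X_j,Y\ra\in\la\alpha,Y\ra+\Z$.
\end{proof}

Let $X\in\alpha+L$. As $MX\equiv X_0\pmod w$, the eigenvalues of $X$ are distinct.
The set $\mD_X=\{H\in\mD\mid X\in V_H\}$ is empty unless they are all real. If they
are, $\mD_X$ consists of the inner products for which the eigenlines are orthogonal.
List the eigenlines by increasing eigenvalue and take the logarithms of the lengths
of eigenvectors. This identifies $\mD_X$ with $\R^n/\R$ up to translation, and so
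orients it. The stabilizer $\G_X$ acts by translations. Put
$$Z(X)=Z_\G(X)=\G_X\backslash\mD_X.$$
It does not change when $X$ is multiplied by a positive scalar. By Lemma
\ref{finite} with $I=0$, the map $Z(X)\to\mY^*$ is proper. Hence a class
$c\in H^{n-1}_c(\mY^*,k)$ has a period $\int_{Z(X)}c\in k$. We define
\begin{equation}\label{deftheta}
\theta_i(c)=\sum_{X\in\G\backslash(\alpha_i+L)}\chi_i(X)
\Bigl(\int_{Z(X)}c\Bigr)\,q^{Q(X)}\qquad(i=1,2).
\end{equation}
The same lemma shows that these are power series in a root of $q$.

\begin{thm}\label{cusps}
For every $c\in H^{n-1}_c(\mY^*,k)$ one has $\theta_1(c)=0$ if and only if
$\theta_2(c)=0$.
\end{thm}

The proof takes up the next two subsections.

\subsection{An indefinite line bundle}\label{bundle}

Let $\Omega$ be the completion of an algebraic closure of $k((q))$, with a
compatible system of roots of $q$, and let $E=\mathbf{G}_m/q^{\Z}$ be the Tate curve
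over $\Omega$. Consider the points
$$e=-q^{1/2},\qquad P=q^{1/M},\qquad R_1=q^{1/\ell^2},\qquad R_2=\psi(1)$$
of $E(\Omega)$. Their orders are $2$, $M$, $\ell^2$ and $\ell^2$. Let
$B=E\otimes L\cong E^{n^2}$, with matrix coordinates $b_{ij}:B\to E$. The group $\G$
acts on $B$. With $\mN=\Oo_E(e)$ we put
$$\mL=\bigotimes_i b_{ii}^*\mN\otimes\bigotimes_{i<j}
\bigl((b_{ij}+b_{ji})^*\mN\otimes b_{ij}^*\mN^{-1}\otimes b_{ji}^*\mN^{-1}\bigr).$$
Let $\mM=\mM_i$ be the pull-back of $\mL$ under translation by
$t_i=P\otimes X_0+R_i\otimes\Pi$. For a subspace $I\subset V$ defined over $\Q$, put
$L_I=L\cap I$ and $B_I=E\otimes L_I\subset B$.

We need the analytic description of $\mM$. Let $\T_I$ be the analytic torus
$\mathbf{G}_m\otimes L_I$ and let $\T=\T_V$. Write $q^Y=q\otimes Y$, so that
$B_I^{\mathrm{an}}=\T_I/q^{L_I}$. The characters of $\T$ are the maps $z\mapsto z^Y$,
$Y\in L$, given by $(a\otimes X)^Y=a^{\la X,Y\ra}$. The function
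$\sum_jq^{j^2/2}z^j$ on $\mathbf{G}_m$ has simple zeros exactly above $e$. Moreover
$$\tr Y^2=\sum_iY_{ii}^2+\sum_{i<j}\bigl((Y_{ij}+Y_{ji})^2-Y_{ij}^2-Y_{ji}^2\bigr).$$
So the local sections of $\mL$ are the functions with
$g(q^Yz)=q^{-Q(Y)}z^{-Y}g(z)$ for $Y\in L$. The point $t_i$ is the image of
$q^{\alpha_i}\zeta_i$, where $\zeta_1=1$ and $\zeta_2=\psi(1)\otimes\Pi$. Hence $\mM$
is the quotient of the trivial bundle on $\T$ by the action
\begin{equation}\label{Laction}
(Y*g)(z)=q^{Q(Y)+\la\alpha,Y\ra}(\zeta z)^Yg(q^Yz)\qquad(Y\in L).
\end{equation}
For $\gamma\in\G$ put
$(\gamma*g)(z)=z^{\gamma\cdot\alpha-\alpha}g(\gamma^{-1}\cdot z)$. The monomials
$$e_X(z)=\chi(X)q^{Q(X)}z^{X-\alpha}\qquad(X\in\alpha+L)$$
satisfy
\begin{equation}\label{permute}
Y*e_X=e_{X+Y},\qquad\gamma*e_X=e_{\gamma\cdot X}.
\end{equation}
Thus $\G\ltimes L$ acts on the trivial bundle, and $\G$ acts on $\mM$. The action on
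the fibre $\mM(0)$ at the origin is trivial. Any two actions of $\G$ on $\mM$ differ
by a character, so this property determines the action algebraically.

For a singular simplex $s$ of $\mD^*$, let $I(s)$ be the sum of the $\fn_W$ over all
walls $F_W$ which contain $s$. It is zero if there is no such wall.

\begin{lemma}\label{cohom}
\textup{(i)} The space $H^j(B,\mM)$ has dimension one for $j=\nu$ and is zero
otherwise.

\textup{(ii)} If $I(s)\neq0$, then $H^j(B_{I(s)},\mM)=0$ for all $j$.
\end{lemma}

\begin{proof}
The bundle $\mL$ is the exterior product of $n$ copies of $\mN$ and $\nu$ copies of
the Poincar\'e bundle on $E\times E$. The cohomology of the former is a line in
degree $0$, and that of the latter is a line in degree $1$ \cite[\S13]{Mumford}.
Part (i) follows from the K\"unneth formula.

The subspaces $W$ with $s\subset F_W$ form a flag, so $I=I(s)$ is totally isotropic.
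On $\T_I$ the multiplier in (\ref{Laction}) is therefore the constant character
$Y\mapsto q^{\la\alpha,Y\ra}\zeta^Y$ of $L_I$. So $\mM|_{B_I}$ is algebraically
equivalent to zero. Invertible functions on $\T_I$ are monomials, so $\mM|_{B_I}$
can be trivial only if this character has values in $q^{\Z}$. That is excluded by
(\ref{nonint}). A non-trivial bundle in $\mathrm{Pic}^0$ has no cohomology
\cite[\S8]{Mumford}.
\end{proof}

Let $R(I)$ be the complex of global sections of the Godement resolution of
$\mM|_{B_I}$ in the Zariski topology. There are restriction maps $R(I)\to R(I')$ for
$I'\subset I$, and isomorphisms $R(I)\to R(\gamma\cdot I)$ for $\gamma\in\G$. If
$s'$ is a face of $s$, then $I(s')\supset I(s)$. So the singular coboundary makes the
first two terms below into double complexes, and we pass to total complexes:
\begin{equation}\label{complexes}
\mC_V=\Bigl(\prod_sR(V)\Bigr)^\G\longrightarrow
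\mC=\Bigl(\prod_sR(I(s))\Bigr)^\G\longleftarrow\mC_0.
\end{equation}
Here $s$ runs over all singular simplices of $\mD^*$, and $\mC_0$ consists of the
$\G$-invariant cochains with values in $R(0)=\mM(0)$ which vanish on every simplex
contained in a wall. The group $\G$ permutes the simplices freely. Hence Lemma
\ref{cohom}(i) gives $H^\nu(\mC_V)=H^\nu(B,\mM)^\G$, and Lemma \ref{cohom}(ii) shows
that $\mC_0\to\mC$ is a quasi-isomorphism.

Let $c\in H^{n-1}_c(\mY^*,k)$. Its Poincar\'e dual lies in
$H_\nu(\mY^*,\partial\mY^*;k)$. Using a triangulation compatible with the corners,
represent the dual by a finite chain whose boundary is a combination of simplices
each lying in a wall. Lift it simplex by simplex to a chain $\xi$ in $\mD^*$.
Evaluation on $\xi$ gives a linear map
$$\Theta_i:\ H^\nu(\mC_V)\to H^\nu(\mC)\cong H^\nu(\mC_0)\to\mM(0).$$
Apart from $\xi$, it depends only on the algebraic data $(E,e,P,R_i)$. We identify
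$\mM(0)$ with $\Omega$ by evaluating functions at $z=1$.

\begin{prop}\label{tate}
The space $H^\nu(\mC_V)$ is one-dimensional, and it has a generator $\Xi$ with
$\Theta_i(\Xi)=\pm\theta_i(c)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{cusps}]
The $j$-invariant of $E$ is transcendental over $k$. Consider pairs consisting of a
$k$-automorphism $\sigma$ of the field $\Omega$, not necessarily continuous, and an
isomorphism $\sigma^*E\cong E$. Igusa's irreducibility theorem (\cite{Igusa},
\cite[Corollary 12.6.2]{KM}) says that these pairs act on the torsion of $E(\Omega)$
through the full group $\Z_p^\times\times\prod_{r\neq p}\SL_2(\Z_r)$. Since
$\ell\nmid2pM$, some pair fixes $e$ and $P$ and carries $R_1$ to $R_2$. The chain
$\xi$ has coefficients in $k$, so transport of structure along this pair takes
$\Theta_1$ to $\Theta_2$. Thus $\Theta_1=0$ if and only if $\Theta_2=0$. Now apply
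Proposition \ref{tate}.
\end{proof}

\subsection{Proof of Proposition \ref{tate}}

We first replace the complexes $R(I)$ by explicit ones. Let $S_\bullet(I)$ be the
singular chain complex of the real vector space $I$, on which $L_I$ acts by
translations, and put
$$R'(I)=\Hom_{L_I}(S_\bullet(I),\Oo(\T_I)).$$
We regard analytic spaces as Berkovich spaces \cite{Berkovich}, so that
$\T_I\to B_I^{\mathrm{an}}$ is a topological covering with group $L_I$. Let $G(I)$
be the complex of global sections of the Godement resolution of $\Oo_{\T_I}$. There
are natural maps
$$R(I)\to G(I)^{L_I}\to\Hom_{L_I}(S_\bullet(I),G(I))\leftarrow R'(I).$$
The first is a quasi-isomorphism by GAGA. The second is one because the terms of
$G(I)$ are coinduced $L_I$-modules. The third is one because the Stein space $\T_I$
has no higher coherent cohomology \cite{Kiehl}. All three commute with restriction
and with $\G$. So we may use $R'$ in place of $R$ in (\ref{complexes}). An element
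of $\mC$ is now an equivariant function of pairs $(s,s')$, where $s'$ is a singular
simplex of $I(s)$, with values in $\Oo(\T_{I(s)})$. The same holds for $\mC_V$, with
$V$ in place of $I(s)$.

\medskip
\noindent\emph{The Thom cocycle.} The quotient of the bundle $\mD\times V$ by its
sub-bundle $\mZ$ has rank $\nu$ and carries an $\SL_n(\R)$-invariant orientation. So
$\G\backslash\mZ$ has a Thom class in $\G\backslash(\mD\times V)$. A manifold with
boundary is homotopy equivalent to its interior. We apply this to
$\G\backslash(\mD^*\times V)$ and to the complement of $\G\backslash\ov\mZ$ in it. It
follows that the Thom class is represented by a $\G$-invariant normalized singular
$\nu$-cocycle $u$ on $\mD^*\times V$ which vanishes on the simplices that miss
$\ov\mZ$. Put $u_1=(\rho_1\times\mathrm{id})^*u$. The prism operator of the homotopy
$\rho_\tau\times\mathrm{id}$ gives a $\G$-invariant cochain $u_2$ with
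$u_1-u=\delta u_2$.

For $v\in\{u,u_1,u_2\}$ consider
\begin{equation}\label{defXi}
\Xi(v)(s,s')=\sum_{X\in\alpha+L}v\bigl(s\times(X-s')\bigr)\,e_X,
\end{equation}
where $\times$ is the Eilenberg--Zilber product. By (\ref{permute}) this expression
is equivariant, and its formation commutes with coboundaries. A series $\sum a_Xe_X$
with $a_X\in k$ converges in $\Oo(\T_I)$ as soon as $Q(X)+\la X,y\ra\to\infty$ on its
support for every $y\in I$.

Apply Lemma \ref{finite}(i) with $C=\rho_1(s)\subset\mD$ and $I=V$. It shows that
$\Xi(u_1)$ is a cocycle of $\mC_V$. Let $\Xi$ be its class. Next apply the lemma with
$C=\bigcup_\tau\rho_\tau(s)$ and $I=I(s)$. The hypothesis holds by (\ref{contract}),
because $C\subset\mD\cup s$. So $\Xi(u)$ and $\Xi(u_2)$ define elements of $\mC$, and
$\Xi(u_1)-\Xi(u)=\delta\,\Xi(u_2)$ there.

\medskip
\noindent\emph{The value of $\Theta$.} By Lemma \ref{finite}(ii), $\Xi(u)(s,s')=0$
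if $s$ lies in a wall. For other $s$ we have $I(s)=0$, and $\Xi(u)(s,s')=0$ when
$\dim s'>0$ because $u$ is normalized. Hence $\Xi(u)\in\mC_0$, and
$$\Theta(\Xi)=\sum_{X\in\alpha+L}u(\xi\times\{X\})\,\chi(X)q^{Q(X)}.$$
Suppose that $X$ has real eigenvalues. The section $H\mapsto X\bmod V_H$ vanishes
transversally along $\mD_X$. Indeed, in an orthonormal eigenbasis its derivative is a
non-zero multiple of $S\mapsto[S,X]$, which maps the symmetric matrices onto the skew
ones. So $u(\cdot\times\{X\})$ is a Thom cocycle of $\mD_X$. The orientation it
induces differs from ours by a sign independent of $X$, since the real matrices with
$n$ distinct real eigenvalues form a connected set. The sum of $u(\xi\times\{X'\})$
over the $\G$-orbit of $X$ is therefore the intersection number of $\xi$ with $Z(X)$,
which is $\pm\int_{Z(X)}c$. This proves that $\Theta(\Xi)=\pm\theta(c)$.

\medskip
\noindent\emph{The class $\Xi$ is not zero.} Since $\dim H^\nu(\mC_V)\leq1$, this is
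all that remains to be shown. Take $s$ to be a point $H$. Then $\Xi(u_1)(H,\cdot)$
gives a class in $H^\nu(L,\Oo(\T))$. Let $V^-$ be the space of skew-symmetric
matrices and $L^-=L\cap V^-\cong\Z^\nu$. The form $Q$ is negative definite on $V^-$,
so it is bounded above on $\alpha+L^-$. Therefore
$$\sum a_Xe_X\longmapsto\sum_{X\in\alpha+L^-}a_X$$
is a well-defined $L^-$-invariant linear form on $\Oo(\T)$. Restrict our class to
$L^-$, apply this form, and evaluate on the fundamental cycle of $V^-/L^-$. The
result is the intersection number of $\alpha+V^-$ with $V_{\rho_1(H)}$. It equals
$\pm1$, because $V^-$ and $V_{\rho_1(H)}$ are complementary. \qed

\section{Periods of the Shimura class}\label{periods}

We now choose the data of section \ref{theta} and the class $c$. Throughout this
section $n\geq2$, $\ell>n+1$ is a good prime, and $S_0$ is a finite set of primes not
containing $\ell$. We assume given an $(N,p)$-regular $S_{n-1}$-field $K_0$ in which
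$\ell$ is totally ramified.

\subsection{The level}\label{level}

Choose $\pi\in\Oo_{K_0}$ which is a uniformizer above $\ell$. Identify the ring
$\Oo=\Oo_{K_0}\times\Z$ with $\Z^n$, the factor $\Z$ giving the last coordinate. In
this way $\Oo\subset L$. Let $X_0=(\pi,0)\in\Oo$. Its characteristic polynomial $f_0$
is separable.

Choose a prime $w\nmid\ell\,\mathrm{disc}(f_0)$ which is inert in $K_0$. If $n\geq3$,
choose also a prime $w'$, unramified in $K_0$, whose Frobenius is a transposition in
$S_{n-1}$. Let $S$ consist of $S_0$, $N$, $w$, $w'$ and the prime divisors of
$\mathrm{disc}(f_0)$ other than $\ell$.

\begin{lemma}\label{choiceM}
There is a positive integer $M$, whose set of prime divisors is $S$, with the
following properties.
\begin{itemize}
\item[(i)] Let $r\in S$ and let $X\in M_n(\Z_r)$ be congruent to $X_0$ modulo $M$.
Then $X=gX'g^{-1}$, where $g\in\GL_n(\Z_r)$, $g\equiv1\pmod r$, and
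$X'\in\Oo\otimes\Z_r$ has distinct eigenvalues. If $X$ has characteristic polynomial
$f_0$, then $X'=X_0$.
\item[(ii)] If $X\in X_0+ML$ has real eigenvalues and $Q(X)=Q(X_0)$, then $X$ has
characteristic polynomial $f_0$.
\end{itemize}
\end{lemma}

\begin{proof}
As $X_0$ has distinct eigenvalues, the map $(g,X')\mapsto gX'g^{-1}$ is a submersion
at $(1,X_0)$. So it takes neighbourhoods of that point to neighbourhoods of $X_0$.
Only finitely many elements of $\Oo\otimes\Z_r$ have characteristic polynomial $f_0$.
This gives (i) once $M$ is sufficiently divisible. In (ii), the coefficients of the
characteristic polynomial are bounded in terms of $Q(X_0)$ and congruent to those of
$f_0$ modulo $M$. It is enough to take $M$ large.
\end{proof}

Let $\fA\subset M_n(\Z_\ell)$ be the order of matrices which are upper triangular
modulo $\ell$. Its radical is $\varpi\fA=\fA\varpi$, where $\varpi^n=\ell$. Define
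$U=\prod U_r\subset\GL_n(\widehat\Z)$ as follows:
\begin{itemize}
\item for $r\in S$, $U_r$ is the stabilizer of $X_0$ modulo $M$;
\item $U_\ell$ consists of the elements of $\fA^\times$ whose first $n-1$ diagonal
entries are congruent to $1$ modulo $\ell$;
\item $U_r=\GL_n(\Z_r)$ for all other $r$.
\end{itemize}
The group $U$ contains $\mathrm{diag}(1,\dots,1,\widehat\Z^\times)$, so
$\det U=\widehat\Z^\times$. The group $\G'=U\cap\SL_n(\Z)$ lies in a pro-$\ell$
subgroup of $\GL_n(\Z_\ell)$. As $\ell-1>n$, it is torsion-free.

Put $\mE=\fA^\times\varpi^{n-1}$. This set is a union of cosets of $\ell\fA$, hence
of $\ell^2M_n(\Z_\ell)$, and it is stable under conjugation by $\fA^\times$. Let
$\ov\mE$ be its image in $L/\ell^2L$. The eigenvalues of an element of $\mE$ have
valuation $(n-1)/n$. So such an element generates a totally ramified extension of
$\Q_\ell$ of degree $n$. For $\Pi\in\ov\mE$, lifted to $L$, let $U_\Pi$ and $\G_\Pi$
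be its stabilizers modulo $\ell^2$ in $U$ and $\G'$. We will apply section
\ref{theta} with $\G=\G_\Pi$.

\subsection{The Shimura class}

Let $u\in U_N$. By Lemma \ref{choiceM}(i), $uX_0u^{-1}=gX_0g^{-1}$ with
$g\equiv1\pmod N$, and then $g^{-1}u\in(\Oo\otimes\Z_N)^\times$. So the reduction of
$U$ modulo $N$ lies in $(\Oo/N)^\times=(\F_N^\times)^n$. Applying $\log$ gives
homomorphisms
$$x_1,\dots,x_n:U\to\F_p,$$
where $x_n$ belongs to the factor $\Z$ of $\Oo$. Their sum vanishes on $\G'$. The
\emph{Shimura class} is
$$c_0=x_1\cup\dots\cup x_{n-2}\cup x_n\in H^{n-1}(\G',\F_p)=H^{n-1}(\ov\mY,\F_p),
\qquad\ov\mY=\G'\backslash\ov\mD.$$
We need to lift it to a class with compact support on $\G'\backslash\mD^*$.

The only non-zero proper subspaces of $\F_w^n$ stable under $X_0$ are its kernel and
its image. These are a line and a complementary hyperplane. So every exceptional $W$
is a line or a hyperplane, and distinct exceptional walls are disjoint. Their image
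$\partial\subset\ov\mY$ is a finite disjoint union of spaces $\G'_W\backslash F_W$,
and $H_c^*(\G'\backslash\mD^*)=H^*(\ov\mY,\partial)$.

The class $c_0$ vanishes on $\partial$. Indeed, $\G'_W$ acts by $\pm1$ on a primitive
vector or covector, and it acts diagonally on $\Oo/N=\F_N^n$. Hence some $x_j$
vanishes on $\G'_W$. The restrictions of $x_1,\dots,x_n$ then span a space of
dimension at most $n-2$. As $p$ is odd, any cup product of $n-1$ of them is zero.

Let $\partial'\subset\partial$ be the union of the components belonging to the
exceptional $W$ of the following two kinds. For these we define $\beta(W)\in\F_p$.
\begin{itemize}
\item $W$ has the same reduction modulo $N$ as $\ker X_0$. Then $W$ is spanned by a
primitive vector $a$, and $\beta(W)=\log a_n$.
\item $W$ has the same reduction modulo $N$ as $\im X_0$. Then $W$ is the kernel of
a primitive covector $a^*$, and $\beta(W)=-\log a^*_n$.
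\end{itemize}
Here kernel and image are taken in $\Q^n$. We have
$\beta(\gamma W)=\beta(W)+x_n(\gamma)$ for $\gamma\in\G'$. So $\beta$ trivializes
the $\F_p$-torsor $x_n$ over $\partial'$, and it defines a lift
$\tilde x_n\in H^1(\ov\mY,\partial';\F_p)$. The class
$x_1\cup\dots\cup x_{n-2}\cup\tilde x_n$ restricts to zero on
$\partial\setminus\partial'$. Therefore it lifts to a class
$$c\in H^{n-1}(\ov\mY,\partial;\F_p)=H_c^{n-1}(\G'\backslash\mD^*,\F_p),$$
which we fix. We write $\theta_i(\Pi)$ for the series (\ref{deftheta}) attached to
$\Pi$, $\G_\Pi$ and the pull-back of $c$.

\subsection{Adelic description of the cycles}\label{adelic}

Let $U'\subset U$ be an open subgroup and $\G=U'\cap\SL_n(\Z)$. Let
$\mS\subset M_n(\Af)$ be a compact set which is stable under conjugation by $U'$.
Let $X_1\in M_n(\Q)$ have $n$ distinct real eigenvalues. Denote its characteristic
polynomial by $f$ and its centralizer in $\GL_n$ by $T$. A superscript $+$ means
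positive determinant. By strong approximation for $\SL_n$,
$$G':=\{g\in\GL_n(\Af)\mid\det g\in\Q_{>0}\det U'\}=\GL_n(\Q)^+U'.$$
The group $T(\Q)$ has elements of negative determinant. So every rational matrix with
characteristic polynomial $f$ has the form $X=\gamma^{-1}X_1\gamma$ with
$\gamma\in\GL_n(\Q)^+$. The map $X\mapsto\gamma$ identifies the finite set of
$\G$-classes of such matrices in $\mS$ with
\begin{equation}\label{double}
T(\Q)^+\backslash\{g\in G'\mid g^{-1}X_1g\in\mS\}/U'.
\end{equation}
The group $T'=T(\Af)\cap G'$ acts on this set. We call its orbits \emph{packets}.
The packet of $g$ is
\begin{equation}\label{packet}
T'/T(\Q)^+U_g,\qquad U_g=T(\Af)\cap gU'g^{-1}.
\end{equation}
For every $X$ in this packet, the isomorphism $\Q[X]\cong\Q[X_1]$ takes $\G_X$ to
$T(\Q)^+\cap U_g$, and it takes $x_j$ to the map
$\varepsilon\mapsto x_j(g^{-1}\varepsilon g)$. Both are constant along the packet.

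\subsection{The first expansion}

\begin{prop}\label{first}
Suppose that $\theta_1(\Pi)\neq0$ for some $\Pi\in\ov\mE$. Then there is an
$(N,p)$-regular field $K$ of degree $n$, totally ramified at $\ell$, such that
$K\otimes\Q_r\cong(K_0\otimes\Q_r)\times\Q_r$ for all $r\in S$.
\end{prop}

\begin{proof}
Group the terms of $\theta_1(\Pi)$ by characteristic polynomial. For some polynomial
$f$ with real roots, the sum of the periods is not zero. Apply section \ref{adelic}
with $U'=U_\Pi$ and $\mS=\alpha_1+L\otimes\widehat\Z$. We obtain a packet over which
the sum of the periods is not zero. Let $X$ belong to it, and put $K=\Q[X]$.

We have $\ell^2X\in\mE$. So $K$ is a totally real field of degree $n$, totally
ramified at $\ell$. For $r\in S$ we have $MX\equiv X_0\pmod M$ in $M_n(\Z_r)$, so
Lemma \ref{choiceM}(i) gives the stated completions. In particular $N$ splits
completely in $K$. The conjugating matrix in that lemma is trivial modulo $N$. Hence
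the restriction of $(x_1,\dots,x_n)$ to $\G_X\subset\Oo_K^\times$ is $\log_K$, for a
suitable order of the primes above $N$.

By Dirichlet's unit theorem $Z(X)$ is a compact torus. If
$\varepsilon_1,\dots,\varepsilon_{n-1}$ is an oriented basis of $\G_X$, then
$$\int_{Z(X)}c=\int_{Z(X)}c_0=
\det\bigl(x_j(\varepsilon_m)\bigr)_{j\neq n-1,\ 1\leq m\leq n-1}.$$
The orientation depends only on the order of the roots of $f$. So the period is
constant along the packet. It follows that the period is non-zero and that the size
of the packet is prime to $p$.

The first fact says that $\log_K$ has rank $n-1$. For the second, note that $U_\Pi$
contains the scalars $1+\ell\Z_\ell$ and that $\ell\nmid n$. So the index of
$\det U_\Pi$ in $\widehat\Z^\times$ divides $\ell-1$, and so does the index of $T'$
in $T(\Af)$. The group (\ref{packet}) therefore maps onto a subgroup of the class
group of $K$ whose index divides $\ell-1$. Since $p\nmid\ell-1$, we get $p\nmid h_K$.
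\end{proof}

\subsection{The second expansion}

\begin{prop}\label{second}
There is $\Pi\in\ov\mE$ with $\theta_2(\Pi)\neq0$.
\end{prop}

We need two lemmas. Let $\mS_0$ be the set of $X\in X_0+ML$ with characteristic
polynomial $f_0$. For $X\in\mS_0$ put
$$\ind(X)=[\Z^n:(\Z^n\cap\ker X)\oplus(\Z^n\cap\im X)].$$
The same formula defines $\ind(X)$ for matrices over $\Z_\ell$. We identify $\Q[X]$
with $K_0\times\Q$ by $X\mapsto(\pi,0)$. The first projection embeds $\G'_X$ as a
torsion-free subgroup of finite index in $\Oo_{K_0}^\times$.

Fix an orientation of $\Oo_{K_0}^\times\otimes\R$. For a torsion-free subgroup
$\Delta\subset\Oo_{K_0}^\times$ of finite index, with oriented basis
$(\varepsilon_m)$, let
$$\Reg(\Delta)=\det\bigl(x_j(\varepsilon_m)\bigr)_{1\leq j,m\leq n-2}\in\F_p,$$
where $(x_1,\dots,x_{n-1})=\log_{K_0}$. For $n=2$ this is $1$. Let $\Reg_0$ be the
value for a system of fundamental units. Then $\Reg_0\neq0$ because $K_0$ is regular,
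and
\begin{equation}\label{regindex}
\Reg(\Delta)=\tfrac12[\Oo_{K_0}^\times:\Delta]\,\Reg_0.
\end{equation}

\begin{lemma}\label{cylinder}
For $X\in\mS_0$ we have $\int_{Z_{\G'}(X)}c=\pm\Reg(\G'_X)\log\ind(X)$, where the
sign does not depend on $X$.
\end{lemma}

\begin{proof}
The group $\G'_X$ preserves the length of a vector of $\ker X$ and the covolume of a
lattice in $\im X$. So $Z_{\G'}(X)$ is the product of the torus
$\G'_X\backslash(\Oo_{K_0}^\times\otimes\R)$ and a line. The comparison of
orientations depends only on $f_0$. The two ends of the line converge to the walls of
$\ker X$ and of $\im X$. These subspaces are exceptional, since $X\equiv X_0\pmod w$.
By Lemma \ref{choiceM}(i) for $r=N$, they are of the first and of the second kind
respectively, and $(x_1,\dots,x_{n-1})$ restricts to $\log_{K_0}$ on $\G'_X$.

Thus the compactified cylinder is a cycle relative to $\partial'$. By the K\"unneth
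formula, the value of $x_1\cup\dots\cup x_{n-2}\cup\tilde x_n$ on it is
$$\pm\Reg(\G'_X)\bigl(\beta(\ker X)-\beta(\im X)\bigr)
=\pm\Reg(\G'_X)\log(a_n^*a_n).$$
All coordinates of $a$ but the last vanish modulo $N$. Hence
$a_n^*a_n\equiv a^*(a)=\pm\ind(X)\pmod N$.
\end{proof}

\begin{lemma}\label{local}
Let $\mS_\ell$ be the set of $X\in\varpi\fA$ with characteristic polynomial $f_0$ and
$\ind(X)\neq1$. It is a single conjugacy class under $\fA^\times$. For
$X\in\mS_\ell$ we have $\ind(X)=\ell$, and the centralizer of $X$ in $\fA^\times$ has
index $\ell-1$ in the maximal compact subgroup of $\Q_\ell[X]^\times$.
\end{lemma}

\begin{proof}
Let $F=K_0\otimes\Q_\ell$, with ring of integers $\fo=\Z_\ell[\pi]$. Consider chains
of lattices $(\Lambda_j)_{j\in\Z}$ in $F\times\Q_\ell$ such that
$$[\Lambda_j:\Lambda_{j+1}]=\ell,\qquad\Lambda_{j+n}=\ell\Lambda_j,\qquad
(\pi,0)\Lambda_j\subset\Lambda_{j+1}.$$
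The group $\fA^\times$ is the stabilizer of the chain $(\varpi^j\Z_\ell^n)$. So the
$\fA^\times$-classes of $X\in\varpi\fA$ with characteristic polynomial $f_0$
correspond to the orbits of $F^\times\times\Q_\ell^\times$ on these chains. The index
of $X$ is that of $(\Lambda_0\cap F)\oplus(\Lambda_0\cap\Q_\ell)$ in $\Lambda_0$.

Each $\Lambda_j\cap F$ is stable under $\pi$, so it is a fractional ideal. After
scaling we may assume that $\Lambda_0=\pi\fo+\Z_\ell(y,1)$. Stability under $(\pi,0)$
gives $y\in\fo$. If the index is not $1$, then $y$ is a unit, and we may scale it to
be $1$. Then $\Lambda_0$ is the order of pairs in $\fo\times\Z_\ell$ with equal
residues, and the index is $\ell$.

Now $\Lambda_1$ contains $(\pi,0)\Lambda_0+\ell\Lambda_0=\pi\fo\times\ell\Z_\ell$, so
it equals this lattice. Both $\Lambda_1$ and $\Lambda_n=\ell\Lambda_0$ project onto
$\ell\Z_\ell$. Hence $\Lambda_j\cap F=\pi^j\fo$ and
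$\Lambda_j=\pi^j\fo+\ell\Lambda_0$ for $1\leq j\leq n$. Conversely these lattices
define a chain with the required properties. Its stabilizer is $\Lambda_0^\times$,
which has index $\ell-1$ in $\fo^\times\times\Z_\ell^\times$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{second}]
By Lemma \ref{choiceM}(ii), the coefficient of $q^{Q(\alpha_2)}$ in $\theta_2(\Pi)$
is a root of unity times
$$b(\Pi)=\sum_{X\in\G_\Pi\backslash\mS_0}\psi(M^{-1}\la\Pi,X\ra)
\int_{Z_{\G_\Pi}(X)}c.$$
The degree of $Z_{\G_\Pi}(X)\to Z_{\G'}(X)$ is the size of the $\G'_X$-orbit of $\Pi$
in $\ov\mE$. Counting the $\G'$-orbits of pairs $(\Pi,X)$ in two ways, we get
\begin{equation}\label{unfold}
\sum_{\Pi\in\G'\backslash\ov\mE}b(\Pi)=
\sum_{X\in\G'\backslash\mS_0}\phi(X)\int_{Z_{\G'}(X)}c,\qquad
\phi(X)=\sum_{\Pi\in\ov\mE}\psi(M^{-1}\la\Pi,X\ra).
\end{equation}
It suffices to show that this sum is not zero.

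The function $\phi$ on $M_n(\Z_\ell)$ is invariant under conjugation by $\fA^\times$.
As $\mE$ is a union of cosets of $\ell\fA$, we have $\phi(X)=0$ unless
$\tr(\fA X)\subset\ell\Z_\ell$, that is, unless $X\in\varpi\fA$. Let $X=\varpi A$
with $A\in\fA$, and let $\Pi=u\varpi^{n-1}$ with $u\in\fA^\times$. Then
$\la\Pi,X\ra\equiv\ell\sum_ju_{jj}A_{jj}\pmod{\ell^2}$. So $\phi(X)$ is a power of
$\ell$ times a product of $n$ factors, each equal to $\ell-1$ or to $-1$. In
particular $\phi(X)\neq0$ in $k$.

Let $r\neq\ell$. The matrices in $M_n(\Z_r)$ which are congruent to $X_0$ modulo $M$
and have characteristic polynomial $f_0$ form the $U_r$-conjugacy class of $X_0$. For
$r\in S$ this follows from Lemma \ref{choiceM}(i). For $r\notin S$ it holds because
$\Z_r[X_0]$ is a maximal order. In both cases the centralizer of $X_0$ in $U_r$ is
$(\Oo\otimes\Z_r)^\times$. It follows that $\ind(X)$ is a power of $\ell$ for all
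$X\in\mS_0$. By Lemmas \ref{cylinder} and \ref{local}, the sum (\ref{unfold}) equals
\begin{equation}\label{almost}
\pm\,\phi(\mS_\ell)\,\log\ell\sum_{X\in\G'\backslash(\mS_0\cap\mS_\ell)}\Reg(\G'_X),
\end{equation}
where $\phi(\mS_\ell)\neq0$ is the common value of $\phi$ on $\mS_\ell$.

We compute the last sum by section \ref{adelic}, with $U'=U$ and $X_1=X_0$. Here
$T'=T(\Af)$. The units of $\Oo$ of positive determinant project isomorphically onto
$\Oo_{K_0}^\times$, and $(1,-1)$ is a unit of negative determinant. So the packet
(\ref{packet}) has
$$h_{K_0}\,[\widehat\Oo^\times:U_g]\big/[\Oo_{K_0}^\times:\G'_X]$$
elements. By (\ref{regindex}) it contributes
$\frac12h_{K_0}\Reg_0\,[\widehat\Oo^\times:U_g]$. By the previous paragraph and Lemma
\ref{local}, the packets correspond to the orbits of a centralizer of index $\ell-1$
on $\fA^\times/U_\ell$. For each of them, $[\widehat\Oo^\times:U_g]$ is $\ell-1$
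times the size of the orbit. These indices add up to
$(\ell-1)[\fA^\times:U_\ell]=(\ell-1)^n$. Hence (\ref{almost}) equals
$$\pm\tfrac12\,\phi(\mS_\ell)\,(\ell-1)^n\,\log\ell\cdot h_{K_0}\Reg_0.$$
This is not zero, because $\ell$ is good and $K_0$ is regular.
\end{proof}

\section{Regular fields}\label{fields}

We can now prove the first main result.

\begin{thm}\label{thmfields}
Let $p$ be an odd prime, $N\equiv1\pmod p$ a prime, $n\geq1$ an integer and $S_0$ a
finite set of primes. For every good prime $\ell>n+1$ outside $S_0$ there is an
$(N,p)$-regular $S_n$-field $K$ in which $\ell$ is totally ramified and all primes of
$S_0$ split completely.
\end{thm}

\begin{proof}
We use induction on $n$. For $n=1$ take $K=\Q$. Let $n\geq2$, and let $K_0$ be a
field with the required properties in degree $n-1$. By Proposition \ref{second} there
is $\Pi$ with $\theta_2(\Pi)\neq0$. By Theorem \ref{cusps}, $\theta_1(\Pi)\neq0$. Let
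$K$ be the field given by Proposition \ref{first}. The primes of $S_0\subset S$ split
completely in it.

It remains to determine the Galois group when $n\geq3$. It is transitive. The
completions at $w$ and $w'$ show that it contains an $(n-1)$-cycle and a
transposition. So it is doubly transitive and contains all transpositions.
\end{proof}

\section{Galois representations and Selmer groups}\label{selmer}

\subsection{The lattice}

Let $f=\sum a_mq^m$ be a newform of weight $2$ for $\G_0(N)$, and let $\Oo_f$ be the
ring of integers of its coefficient field. Let $\lambda\mid p$ be a prime of $\Oo_f$,
with residue field $\F$, such that
\begin{equation}\label{eis}
a_r\equiv1+r\pmod\lambda\qquad\text{for all primes }r\nmid pN.
\end{equation}
The abelian variety $A_f$ attached to $f$ has good reduction outside $N$ and is
semistable at $N$. The $\lambda$-adic representation of $f$ is irreducible. By
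(\ref{eis}), its reduction has constituents $\F$ and $\F(1)=\F\otimes\mu_p$. Ribet's
lemma \cite[Proposition 2.1]{Ribet} says that in this situation there is a stable
lattice whose reduction is non-split, with the two constituents in either prescribed
order. So there is an abelian variety $A/\Q$, isogenous to $A_f$ and with an action of
$\Oo_f$, for which we have a non-split sequence
\begin{equation}\label{ext}
0\to\F\to A[\lambda]\to\F(1)\to0.
\end{equation}

\begin{lemma}\label{localgal}
\textup{(i)} Over $\Z_p$ the finite flat group scheme $A[\lambda]$ is the direct sum
of the constant scheme $\F$ and of $\F\otimes\mu_p$, compatibly with
\textup{(\ref{ext})}.

\textup{(ii)} The inertia invariants of $A[\lambda^\infty]$ at $N$ form a divisible
module, whose $\lambda$-torsion is the submodule $\F$ of \textup{(\ref{ext})}.
\end{lemma}

\begin{proof}
As $p$ is odd, a finite flat commutative $p$-group scheme over $\Z_p$ is determined by
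its generic fibre \cite[Th\'eor\`eme 3.3.3]{Raynaud}. So the closure of $\F$ is
constant, and the quotient by it is $\F\otimes\mu_p$. The identity component of
$A[\lambda]$ maps isomorphically onto this quotient. This proves (i).

Suppose that $A[\lambda]$ were unramified at $N$. By (i), the class of (\ref{ext}) in
$H^1(\Q,\F(-1))$ would be everywhere unramified. So the $\omega^{-1}$-eigenspace of
the $p$-class group of $\Q(\mu_p)$ would be non-zero, where $\omega$ is the mod $p$
cyclotomic character. For $p=3$ the class group is trivial. For $p\geq5$, Herbrand's
theorem would force $p$ to divide the numerator of $B_2=1/6$. Hence $A[\lambda]$ is
ramified at $N$.

Inertia at $N$ acts unipotently on the $\lambda$-adic Tate module, through a procyclic
quotient. By what we just saw, a generator acts in a suitable basis by
$\left[\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right]$. So the invariants of
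$A[\lambda^\infty]$ are divisible of corank one. Their $\lambda$-torsion is a line
containing $\F$.
\end{proof}

\subsection{The Selmer group}

\begin{prop}\label{descent}
Let $K$ be an $(N,p)$-regular field in which $p$ splits completely. Then $A(K)$ is
finite and $\Sha(A/K)[\lambda^\infty]=0$.
\end{prop}

\begin{proof}
Let $\Sel\subset H^1(K,A[\lambda])$ be the Selmer group of the isogeny
$A\to A/A[\lambda]=A\otimes_{\Oo_f}\lambda^{-1}$. There is an exact sequence
$$0\to A(K)\otimes_{\Oo_f}(\lambda^{-1}/\Oo_f)\to\Sel\to\Sha(A/K)[\lambda]\to0.$$
Since $A(K)[\lambda]\neq0$, the first term has $\F$-dimension greater than the
$\Oo_f$-rank of $A(K)$. So it is enough to show that $\dim_\F\Sel\leq1$.

Let $\kappa\in\Sel$ and let $\kappa'$ be its image in
$H^1(K,\F(1))=K^\times\otimes\F$. At a finite place $v\nmid pN$ the class $\kappa$ is
unramified. At $v\mid p$ it comes from the flat cohomology of $A[\lambda]$ over
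$\Z_p$. In both cases $\kappa'$ has valuation zero at $v$; for $v\mid p$ we use Lemma
\ref{localgal}(i). Now let $v\mid N$. Then $A(K_v)$ has a pro-$N$ subgroup of finite
index. So $\kappa$ is represented at $v$ by a cocycle $\sigma\mapsto\sigma y-y$, where
$y\in A[\lambda^\infty]$ is obtained by dividing a $K_v$-rational point by a
uniformizer at $\lambda$. By Lemma \ref{localgal}(ii) we may take $y$ fixed by inertia,
and the cocycle then has values in $\F$. Thus $\kappa'$ is trivial at $v$. By Lemma
\ref{cft}(i), $\kappa'=0$.

Hence $\kappa$ comes from a character $\eta\in H^1(K,\F)$. At $v\nmid pN$, inertia
acts trivially on $A[\lambda]$, so $\eta$ is unramified together with $\kappa$. At
$v\mid p$, the splitting in Lemma \ref{localgal}(i) shows that $\eta$ is a flat class
for a constant group scheme, so it is unramified too. By Lemma \ref{cft}(ii), such
characters form an $\F$-space of dimension one.
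\end{proof}

\subsection{The Eisenstein quotient}

We recall from \cite[II.9 and II.10]{Mazur} that the $p$-Eisenstein quotient $J^{(p)}$
of $J_0(N)$ is isogenous to a product of varieties $A_f$, each of which satisfies
(\ref{eis}) for some $\lambda\mid p$. It is non-zero when $p$ divides the numerator of
$(N-1)/12$.

\begin{thm}\label{thmmain}
Let $N$ be a prime and $p$ an odd prime dividing the numerator of $(N-1)/12$. Let
$n\geq2$ and let $S_0$ be a finite set of primes. Let $C/\Q$ be a smooth geometrically
connected curve with a non-constant morphism to $J^{(p)}$ over $\Q$, for instance
$C=X_0(N)$. Then there are infinitely many totally real $S_n$-fields $K$, split
completely at the primes of $S_0$, such that $J^{(p)}(K)$ is finite and
$$J^{(p)}(K)=J^{(p)}(\Q),\qquad C(K)=C(\Q).$$
\end{thm}

\begin{proof}
We may assume that $p\in S_0$. For each large good prime $\ell$ let $K$ be the field
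given by Theorem \ref{thmfields}. It ramifies at $\ell$, so we obtain infinitely many
fields. By Proposition \ref{descent}, applied to each factor, $J^{(p)}(K)$ is finite.

The odd prime $p$ splits in $K$ and is a prime of good reduction. So the finite group
$J^{(p)}(K)$ injects into $J^{(p)}(\F_p)$, and its order is prime to $\ell$ when $\ell$
is large. The field of definition of any of its points is then unramified at $\ell$.
It is also a subfield of $K$, in which $\ell$ is totally ramified. So it is $\Q$, and
$J^{(p)}(K)=J^{(p)}(\Q)$.

It follows that $C(K)$ lies in the inverse image of $J^{(p)}(\Q)$ in $C(\ov\Q)$. This
is a finite set which does not depend on $K$. For large $\ell$ the fields of definition
of its points are unramified at $\ell$, and we conclude in the same way. Finally, the
image of $X_0(N)$ generates $J_0(N)$, so its map to $J^{(p)}$ is not constant.
\end{proof}

\begin{example}
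Take $N=11$ and $p=5$. The variety $A$ of (\ref{ext}) is the elliptic curve
$X_1(11):y^2+y=x^3-x^2$. For every $n\geq2$ there are infinitely many totally real
$S_n$-fields $K$ over which this curve has exactly five points and
$\Sha(A/K)[5^\infty]=0$. The five points are cusps, so no elliptic curve over such a
field has a $K$-rational point of order $11$.
\end{example}

\end{document}
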